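\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\TF}{{\rm TF}}
\newcommand{\kc}{\kappa_{\rm cr}}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bO}{\mathbf O}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\title{The Scott correction in a self-generated magnetic field:\\
the whole stability range and the optimal remainder}
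\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a neutral molecule of total nuclear charge $Z$ with Pauli kinetic energy, coupled to a classical magnetic field over which the energy is minimized. We prove the expansion $c_1Z^{7/3}+c_2Z^2+O(Z^{5/3})$ of the ground state energy for all values of $Z\alpha^2$ below the threshold at which the molecule becomes unstable. The order of the remainder is optimal. We also show that the Scott coefficient $c_2$ undergoes a transition. It keeps exactly its non-magnetic value up to a positive coupling, which lies strictly below the threshold, and it decreases strictly from there on.
\end{abstract}

\section{Introduction and the main result}

Let $M$ nuclei with charges $Z_k>0$ be fixed at $R_k\in\mathbb R^3$, and let $Z=\sum_kZ_k$ be an integer. A vector potential is a field $A\in L^6(\mathbb R^3,\mathbb R^3)$ with finite $\|\nabla A\|$, where $\|\cdot\|$ is the $L^2$ norm. We write $B=\nabla\times A$ and $D_A=\sigma\cdot(-i\nabla+A)$. The Hamiltonian of the neutral molecule is
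\[
H(A)=\sum_{i=1}^Z\Big(D_{A,x_i}^2-\sum_{k=1}^M\frac{Z_k}{|x_i-R_k|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}
\quad\text{on }\bigwedge^ZL^2(\mathbb R^3,\mathbb C^2).
\]
With $\alpha$ the fine structure constant, its absolute ground state energy is
\[
E_{\rm abs}=\inf_A\Big\{\inf\operatorname{Spec}H(A)+\frac1{8\pi\alpha^2}\|\nabla A\|^2\Big\}.
\]
Since $\|\nabla A\|^2=\|B\|^2+\|\nabla\cdot A\|^2$, gauge invariance shows that this is the usual definition.

Zero modes of $D_A$ make the system unstable at large coupling \cite{FLL,LY}. Let $P_A$ be the projection onto $\ker D_A$ and define
\begin{equation}\label{kcr}
\kc=\inf_{A:\,P_A\ne0}\ \frac{\|\nabla A\|^2}{\Tr(|x|^{-1}P_A)}.
\end{equation}
This is the many-electron analogue of the critical constant of \cite{FLL}. We will see that $0<\kc<\infty$. Let $E^\TF(\mathbf z,\mathbf r)$ be the Thomas-Fermi energy of the neutral molecule with charges $\mathbf z$ at positions $\mathbf r$.

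\begin{theorem}\label{main}
There are a universal constant $\kappa_1\in(0,\kc)$ and a universal continuous function $S:(0,\kc)\to\mathbb R$, with
\[
S=\tfrac18\ \text{ on }(0,\kappa_1],\qquad S\text{ strictly decreasing on }[\kappa_1,\kc),
\]
such that the following holds. Fix $z_1,\dots,z_M>0$ with $\sum z_k=1$ and distinct points $r_1,\dots,r_M$. Set $Z_k=Zz_k$ and $R_k=Z^{-1/3}r_k$.
\begin{itemize}
\item[(i)] If $\max_k8\pi Z_k\alpha^2\le\bar\kappa<\kc$, then for all large $Z$
\begin{equation}\label{eq:main}
\Big|E_{\rm abs}-Z^{7/3}E^\TF(\mathbf z,\mathbf r)-2\sum_{k=1}^MZ_k^2\,S(8\pi Z_k\alpha^2)\Big|\le CZ^{5/3},
\end{equation}
where $C$ depends only on $\bar\kappa$, $\mathbf z$ and $\mathbf r$.
\item[(ii)] If $\max_k8\pi Z_k\alpha^2\ge\bar\kappa>\kc$, then $E_{\rm abs}=-\infty$ for all large $Z$.
\end{itemize}
\end{theorem}

\begin{remark}
Erd\H os, Fournais and Solovej \cite{EFS3} proved \eqref{eq:main} for small $\bar\kappa$ with remainder $o(Z^2)$. Our $S$ necessarily agrees with theirs where the latter is defined. They conjectured that $S$ is strictly decreasing, and they left open whether it might be constant all the way up to the instability. Neither is the case.
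\end{remark}

\begin{remark}
The best earlier remainder is $O(Z^{16/9})$, obtained by Ivrii \cite{I2,I3}, again for small $\bar\kappa$. His bound improves to $O(Z^{5/3})$ only if $Z\alpha^2$ tends to zero like a power of $Z$. Whether $S$ depends on $\kappa$ at small coupling, and whether $O(Z^{5/3})$ holds at fixed coupling, are Problems 5.4 and 5.5 of \cite{I2}.
\end{remark}

\begin{remark}
The exponent $5/3$ cannot be lowered. For an atom with $8\pi Z\alpha^2\le\kappa_1$, the choice $A=0$ already produces the negative Dirac-Schwinger term of order $Z^{5/3}$ \cite{FS}. We do not identify the coefficient of $Z^{5/3}$, and we do not treat the borderline value $\kc$ itself.
\end{remark}

Without a magnetic field, the leading term is due to Lieb and Simon \cite{LS}. The Scott term was established in \cite{H,SW} for atoms and in \cite{IS} for molecules. The remainder $O(Z^{5/3})$ was reached in \cite{FS} for atoms and in \cite{I1} for molecules, and we use this non-magnetic result as an input. That a self-generated field leaves the leading term unchanged was shown in \cite{ES}.

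The proof has two parts. The reduction to a one-body operator, in Section~\ref{sec:many}, is standard. The one-body problem is harder. A localization at distance $t/Z$ from a nucleus costs $t^{-1/2}Z^2$ even when no field is present, and such errors both hide the shape of $S$ and prevent a sharp remainder. We therefore estimate the current of the electrons directly. We decompose it dyadically in the energy and in a coupling constant, and we apply the virial identity about the nucleus and about the point of observation. The result is a bound that is linear in the field and has no additive error. At small coupling it forces the minimizing field to vanish (Section~\ref{sec:weak}). At larger coupling a second use of the virial identity shows that the field decays so fast that it does not feel the screening of the nucleus (Section~\ref{sec:sc}).

Several tools are borrowed. Studying minimizers of a smoothed, weighted trace through Maxwell's equation is Ivrii's idea \cite{I3}, and Proposition~\ref{regular} is a version of his regularity estimates. Dilations were used to compute trace differences at non-trapping energies by Robert \cite{R}. The multiplier in Lemma~\ref{apriori} is that of Morawetz \cite{M}. The multiscale localization follows \cite{IS,SS,EFS3}.

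\section{Semiclassical results}\label{sec:results}

From now on lengths are measured in units of $Z^{-1}$ and energies in units of $Z^2$. The field energy becomes $\kappa^{-1}\|\nabla A\|^2$ with $\kappa=8\pi Z\alpha^2$, the repulsion acquires a factor $Z^{-1}$, and the charge $z_k$ sits at $R_k=Z^{2/3}r_k$.

We write $\Tr[H]_-\le0$ for the sum of the negative eigenvalues, and
\[
E_\psi(V,A)=\Tr[\psi(D_A^2-V)\psi]_-,\qquad \Delta_\psi(V,A)=E_\psi(V,A)-E_\psi(V,0).
\]
Fix a smooth radial $0\le\phi\le1$, equal to $1$ on $B(1/2)$ and supported in $B(1)$, such that $(1-\phi^2)^{1/2}$ is smooth. Put $\phi_R=\phi(\cdot/R)$. We often use the magnetic Lieb-Thirring inequality \cite{LLS}
\begin{equation}\label{LT}
\Tr[D_A^2-V]_-\ge-C\int V_+^{5/2}-C\|\nabla A\|^{3/2}\|V_+\|_4 .
\end{equation}
If $\psi$ is supported in a ball or an annulus, only the field energy in a slightly larger set enters the corresponding bound for $E_\psi$. To see this, subtract the mean of $A$ and cut off.

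Let $\cV$ be the class of potentials, smooth away from $0$, such that
\[
|\partial^\beta V|\le C_\beta|x|^{-1-|\beta|},\qquad V\ge c|x|^{-1},\qquad U:=2V+x\cdot\nabla V\ge c|x|^{-1}.
\]
Let $\psi_0\in C_0^\infty(\mathbb R^3)$ be constant near $0$. Let $f_0\in C^\infty(\mathbb R)$ vanish on $[-1,\infty)$ and be affine on $(-\infty,-2]$. For $R\ge1$ define
\begin{equation}\label{Psi}
\tau_0=R^{-3/2},\quad\psi=\psi_0(\cdot/R),\quad f=\tau_0f_0(\cdot/\tau_0),\qquad\Psi(A)=\Tr\psi f(D_A^2-V).
\end{equation}
Constants may depend on the bounds for $V$, $\psi_0$ and $f_0$, but never on $R$.

\begin{theorem}[Weak fields]\label{weak}
There are $c,C>0$ such that $|\Psi(A)-\Psi(0)|\le C\|\nabla A\|^2$ whenever $V\in\cV$ and $\|\nabla A\|\le c$.
\end{theorem}

The next result is a local consequence. The lower bound in it is of the kind proved in \cite{I3}. We need both directions.

\begin{theorem}\label{local}
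Let $p\ell\ge1$ and $\psi\in C_0^\infty(B(\ell))$. Suppose that on $B(2\ell)$
\[
|\partial^\beta\psi|\le C_\beta\ell^{-|\beta|},\qquad|\partial^\beta V|\le C_\beta p^2\ell^{-|\beta|},\qquad|V-p^2|+\ell|\nabla V|\le c_*p^2,
\]
with a small universal $c_*$. Then for every $A$
\[
|\Delta_\psi(V,A)|\le Cp^3\ell+Cp^2\ell\int_{B(2\ell)}|\nabla A|^2 .
\]
\end{theorem}

As in \cite{EFS3}, the Scott function is defined through the hydrogen atom.

\begin{theorem}[The Scott term]\label{scott}
For $0<\kappa<\kc$ the limit
\[
s(\kappa)=\lim_{R\to\infty}\inf_A\big\{\Delta_{\phi_R}(|x|^{-1},A)+\kappa^{-1}\|\nabla A\|^2\big\}
\]
exists, is finite, and is concave in $1/\kappa$. There is $\kappa_1\in(0,\kc)$ such that $s=0$ on $(0,\kappa_1]$ and $s$ is strictly decreasing on $[\kappa_1,\kc)$.
\end{theorem}

We set $S=\frac18+\frac s2$. Let $d(x)$ denote the distance to the nearest nucleus. We say that $V=Z^{-2/3}v(Z^{-2/3}\,\cdot)$ is of \emph{Thomas-Fermi type} if $v$ satisfies
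\[
v\ge c\min(d^{-1},d^{-4}),\qquad|\partial^\beta v|\le C_\beta\min(d^{-1},d^{-4})\,d^{-|\beta|},
\]
and $|\partial^\beta(v-z_k|x-r_k|^{-1})|\le C_\beta d^{-|\beta|}$ near $r_k$. The Thomas-Fermi potential has these properties. The lower bound follows from Teller's lemma and the Sommerfeld asymptotics \cite{L}. The upper bounds follow from \cite[Theorem 7]{SS} and the Thomas-Fermi equation.

Put $R=c_0Z^{2/3}$ with a small $c_0>0$ depending on $v$, and $\phi_k=\phi_R(\cdot-R_k)$.

\begin{theorem}[Semiclassics with Scott term]\label{sc}
Let $V$ be of Thomas-Fermi type and $\max_kz_k\kappa\le\bar\kappa<\kc$. Put $\Sigma=\sum_kz_k^2s(z_k\kappa)$. Then
\begin{equation}\label{sc1}
\inf_A\big\{\Tr[D_A^2-V]_-+\kappa^{-1}\|\nabla A\|^2\big\}=\Tr[-\Delta-V]_-+\Sigma+O(Z^{-1/3}).
\end{equation}
Moreover, given $T\ge1$ and $Z$ large, there are $A$ supported in $\bigcup_kB(R_k,R/4)$ and density matrices $\gamma_k$ such that
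\begin{gather}
\sum_k\Big(\Tr(D_A^2-V)\phi_k\gamma_k\phi_k-E_{\phi_k}(V,0)\Big)+\kappa^{-1}\|\nabla A\|^2\le\Sigma+C_TZ^{-1/3},\label{sc2}\\
\big|\rho_{\gamma_k}-(3\pi^2)^{-1}(V-TR^{-3/2})^{3/2}\big|\le C|x-R_k|^{-2}\quad\text{on }B(R_k,R).\label{sc3}
\end{gather}
The constant in \eqref{sc3} does not depend on $T$.
\end{theorem}

\section{Proof of the main theorem}\label{sec:many}

Let $V$ be the Thomas-Fermi potential and $\rho^\TF=(3\pi^2)^{-1}V^{3/2}$. Then $\int\rho^\TF=Z$, and $V+Z^{-1}\rho^\TF*|x|^{-1}$ is the potential of the nuclei. Write $\cC(\rho)=\frac12\iint\rho(x)\rho(y)|x-y|^{-1}$ and $H_0=-\Delta-V$. We use the following non-magnetic result.

\begin{theorem}[{Ivrii \cite[Section 4]{I1}}]\label{ivrii}
The ground state energy at $A=0$ and the quantity $\Tr[H_0]_--Z^{-1}\cC(\rho^\TF)$ both equal $Z^{1/3}E^\TF(\mathbf z,\mathbf r)+\frac14\sum_kz_k^2+O(Z^{-1/3})$.
\end{theorem}

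\subsection{Lower bound}

Let $\Phi$ be a normalized state, with one-particle density matrix $\gamma_\Phi$ and density $\rho_\Phi$. By \cite[Lemma 4.3]{ES}, written in our units, the expected repulsion is at least
\[
Z^{-1}\cC(\rho_\Phi)-\delta\Tr D_A^2\gamma_\Phi-CZ^{-1}\|\nabla A\|^2-C\delta^{-1}Z^{-1}
\]
for every $\delta>0$. Take $\delta=Z^{-2/3}$ and write
\[
(1-\delta)D_A^2-V=(1-2\delta)(D_A^2-V)+\delta(D_A^2-2V).
\]
Apply \eqref{sc1} to $2V$ at a small fixed coupling. This gives $\Tr[D_A^2-2V]_-\ge-CZ^{1/3}-C\|\nabla A\|^2$. Hence the total energy of $(\Phi,A)$ is at least
\begin{equation}\label{low}
(1-2\delta)\Tr(D_A^2-V)\gamma_\Phi+(\kappa^{-1}-C\delta)\|\nabla A\|^2-Z^{-1}\cC(\rho^\TF)+Z^{-1}\cC(\rho_\Phi-\rho^\TF)-CZ^{-1/3}.
\end{equation}
By Theorem~\ref{scott}, $s$ is a Lipschitz function of $1/\kappa$ away from $\kc$. So \eqref{sc1} and Theorem~\ref{ivrii} yield the lower bound in \eqref{eq:main}.

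\subsection{Upper bound}

Let $\Phi$ be a non-magnetic state within $Z^{-1/3}$ of the ground state energy. By \eqref{low} and Theorem~\ref{ivrii},
\begin{equation}\label{Phi}
\Tr H_0\gamma_\Phi\le\Tr[H_0]_-+CZ^{-1/3},\qquad\cC(\rho_\Phi-\rho^\TF)\le CR .
\end{equation}
Take $A$ and $\gamma_k$ from Theorem~\ref{sc}, put $\tilde\phi=(1-\sum_k\phi_k^2)^{1/2}$, and define
\[
\gamma=\sum_k\phi_k\gamma_k\phi_k+\tilde\phi\gamma_\Phi\tilde\phi .
\]
By \eqref{Phi}, $|\int\phi_k^2(\rho_\Phi-\rho^\TF)|\le C\|\nabla\phi_k^2\|R^{1/2}\le CR$. Together with \eqref{sc3} this gives $\Tr\gamma\le Z+CR-cTR$. We fix $T$ so large that $\Tr\gamma\le Z$.

Next, \eqref{sc3} and the Hardy-Littlewood-Sobolev inequality give $\cC(\phi_k^2(\rho_{\gamma_k}-\rho^\TF))\le CR$. By Hardy's inequality, multiplication by $\tilde\phi^2$ is bounded in the norm $\cC^{1/2}$. Thus $\cC(\rho_\gamma-\rho^\TF)\le CR$.

Finally, $A=0$ on the support of $\tilde\phi$. The IMS formula and \eqref{Phi} show that
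\[
\Tr H_0\tilde\phi\gamma_\Phi\tilde\phi\le\Tr[H_0]_--\sum_kE_{\phi_k}(V,0)+CZR^{-2}+CZ^{-1/3}.
\]
By Lieb's variational principle \cite{L2}, with any missing electrons placed at infinity, the energy is at most
\[
\Tr(D_A^2-V)\gamma+\kappa^{-1}\|\nabla A\|^2-Z^{-1}\cC(\rho^\TF)+Z^{-1}\cC(\rho_\gamma-\rho^\TF).
\]
Now \eqref{sc2} and Theorem~\ref{ivrii} complete the proof of (i).

\subsection{Instability}

Let $z_k\kappa\ge\bar\kappa>\kc$. Choose $A$ and a finite rank projection $P\le P_A$ with $\Tr|x|^{-1}P>\|\nabla A\|^2/\bar\kappa$. Center both at $R_k$ and shrink them by a factor $\lambda$. The energy of this trial state is at most
\[
\lambda\big(z_k\|\nabla A\|^2/\bar\kappa-z_k\Tr|x|^{-1}P+Z^{-1}\cC(\rho_P)\big).
\]
For large $Z$ this tends to $-\infty$ as $\lambda\to\infty$, which proves (ii). \qed

\section{The response to a magnetic field}\label{sec:weak}

Throughout this section $V\in\cV$ and $\|\nabla A\|\le K$. Constants may depend on $K$.

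\subsection{Smoothed counting functions}

Let $N(\xi,e)$ be the number of negative eigenvalues of $D_A^2-V-\xi U+e$. Here $e>0$ and $|\xi|\le\e_0$, with $\e_0$ so small that $V+\xi U\in\cV$. Note that $N=0$ for $e\ge C$. For $0\le\e\le\e_0$, $0<\tau\le C$ and a smooth bump $\varphi$ supported in $[-1,1]\times[1,4]$, put
\[
N_\varphi=\iint\varphi(s,t)N(\e s,\tau t)\,ds\,dt .
\]
All bumps below belong to a bounded family.

A \emph{direction} $O$ is a scalar function $W$, added to $V$, or a vector field $b$, added to $A$. The mixed derivative of $N_\varphi$ in the directions $\bO=(O_1,\dots,O_l)$, with $U$ held fixed, is denoted by $N_\varphi(\bO)$.

Put $w=\e U+\tau$. Along a line $(s,t)=(s_0+\lambda,t_0-\lambda)$, the number $N$ counts the eigenvalues below $\lambda$ of
\[
\cK=w^{-1/2}(D_A^2-V')w^{-1/2},\qquad V'=V+\e s_0U-\tau t_0 .
\]
After a partition of unity in $(s,t)$, $N_\varphi$ is therefore an average of traces of smooth functions of such operators. The derivatives $F$ of these functions are supported in a fixed small interval around $0$. In particular $N_\varphi$ is smooth in the data, and
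\[
N_\varphi(O_1,\dots,O_l)=\int O_1(x)\,n_\varphi(x;O_2,\dots,O_l)\,dx .
\]
Up to sign, $n_\varphi(x)$ is the average of the density of $w^{-1/2}F(\cK)w^{-1/2}$ if $O_1$ is scalar, and of its current if $O_1$ is a vector field. We set $\iota=1$ in the first case and $\iota=2$ in the second.

We use four symmetries.
\begin{itemize}
\item By \emph{gauge invariance}, a gradient direction contributes zero.
\item By \emph{time reversal}, the current vanishes if $A=0$ and all other directions are scalar.
\item Integration by parts gives
\begin{equation}\label{ibp}
N_{\partial_s\varphi}(\bO)=-N_\varphi(\bO,\e U),\qquad N_{\partial_t\varphi}(\bO)=N_\varphi(\bO,\tau),
\end{equation}
and likewise for $n$.
\item $N$ is invariant under \emph{dilations}. With $y$ the position relative to the center of dilation, put $\dot W=2W+y\cdot\nabla W$ and $\dot b=b+y\cdot\nabla b$. Differentiating the invariance gives the virial identity
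\begin{equation}\label{vir}
N_\varphi(\bO,\dot V)+N_\varphi(\bO,\dot A)+N_{s\varphi}(\bO,\e\dot U)-2N_{t\varphi}(\bO,\tau)+\sum_iN_\varphi(\dots,\dot O_i,\dots)=0 .
\end{equation}
If the center is $x$, the same identity holds for $n(x;\cdot)$, with right side $\iota\,n_\varphi(x;\bO)$.
\end{itemize}
Unless stated otherwise the center is the origin, so that $\dot V=U$.

We now decompose $\Psi$. For $\tau=2^n\tau_0$ choose $f_\tau$ with the following properties: $f_{\tau_0}=f$; $f_\tau=0$ on $[-\tau,\infty)$; $f_\tau=f$ on $(-\infty,-2\tau]$; $|f_\tau^{(i)}|\le C\tau^{1-i}$ on $[-4\tau,0]$; and the moments of order $0,1,2$ of $f_\tau-f$ vanish. Put $\varphi_\tau(t)=\tau^{-1}(f_\tau-f_{2\tau})(-\tau t)$. Then
\begin{equation}\label{dec1}
\Psi(A)=\sum_\tau\tau N_{\varphi_\tau}(\tau\psi)\big|_{\e=0}.
\end{equation}
Let $\varphi_0(s)$ be an even bump of integral $1$, and define the bump $\varphi_1$ by $\varphi_1''=2\varphi_0(2\,\cdot)-\varphi_0$. Telescoping gives
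\begin{equation}\label{dec2}
N_{\varphi_\tau}\big|_{\e=0}=N_{\varphi_0\varphi_\tau}\big|_{\e=\e_0}+\sum_{\e=2^{-n}\e_0}N_{\varphi_1''\varphi_\tau}.
\end{equation}

A scalar direction with $|\partial^\beta W|\le Cw|x|^{-|\beta|}$ is called a \emph{spectator}. Examples are $\tau\psi$, $\tau$, $\e\dot U$ and their dotted versions. Spectators do not affect any estimate below. We usually omit them, and the bump, from the notation. In this shorthand \eqref{ibp} and \eqref{vir} say the following. If the bump is an $s$-derivative, then $N(\bO)$ is a finite combination, with bounded coefficients, of
\begin{equation}\label{gv}
\e N(\bO),\qquad\e N(\dots,\dot O_i,\dots),\qquad\e N(\bO,\dot A).
\end{equation}
The last term carries the $s$-primitive of the original bump, so in \eqref{dec2} the rule can be applied to it again. Each application uses up at most one vanishing moment in $t$.

\subsection{A-priori bounds}

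Put $r=(1+|x|^2)^{1/2}$ and
\[
p^2=r^{-1}+\tau,\qquad\Gamma=\frac{\e r^{-1}+\tau}{p^2},\qquad h=\frac1{pr},\qquad\Theta=\frac\Gamma h .
\]
Thus $p$ is the local momentum, $h$ is the local semiclassical parameter, and $\Gamma$ is the relative energy resolution. Let $\Lambda_x$ be $1$ plus the distance from $x$ in the metric $\Gamma p\,|dx|$. For a fixed, arbitrarily large $m$ we measure directions by
\[
|W|_*=\frac{|x|}{r}\frac{|W|}{\Gamma p^2},\qquad|b|_*=\frac{|b|}{\Gamma p},\qquad\|O\|_x=\sup\Lambda_x^{-m}|O|_* .
\]

The \emph{flat problem} at a point $x_0$ with $|x_0|\ge C$ is obtained as follows. Subtract $A(x_0)$ from $A$. Modify $V$, $U$, $A$ and the directions outside $B(x_0,r/8)$ so that they are constant outside $B(x_0,r/4)$, with $U\asymp1/r$ and with $V$ negative there. Freeze $p$ and $\Gamma$ at their values at $x_0$.

\begin{lemma}\label{apriori}
Let $|x|\ge2$, $\beta\ge h(x)$ and $|B|\le\beta p(x)^2$ on $B(x,r/4)$.
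\begin{itemize}
\item[(a)] We have
\[
|n(x;O_2,\dots,O_l)|\le Cp^\iota\,\Gamma^{-1}(\Gamma+\beta+\beta^{3/2})\prod_i\|O_i\|_x ,
\]
also for a flat problem. For $|x|\le C$ the bound is $C\Gamma^{-1}|x|^{(1-\iota)/2}\prod\|O_i\|_x$, with no assumption on $B$. For $\e=0$, the density and the current of a bounded function of $D_A^2-V$ supported in $[-4\tau,0]$ obey these bounds multiplied by $\tau$.
\item[(b)] If $\tau r\ge C$, the bound gains a factor $\Theta^{-m}$.
\item[(c)] If $|B|\le cr^{-3/2}$ everywhere, with $c$ small, and $\Theta(x)\le1$, the bound gains a factor $\Theta^\eta$ for some $\eta>0$.
\item[(d)] If $x\in B(x_0,r/16)$ and $\Theta\ge1$, passing to the flat problem at $x_0$ changes $n$ by at most $\Theta^{-m}$ times the bound in (a).
\end{itemize}
Without any assumption on $B$, parts (a) and (b) hold with constants depending on $\tau$.
\end{lemma}

\begin{proof}
\step{Step 1: Weighted energy bound.}
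Let $G(\zeta)=(D_A^2-V'-\zeta w)^{-1}$ with $|\zeta|\le C$, and let
\[
\|v\|_\cH^2=\int\Gamma\big(p^2|v|^2+|D_Av|^2\big).
\]
For $|x|\ge1$ we have $w\asymp\Gamma p^2$ and $|V'|\le Cp^2$. The singularity at $0$ is harmless, because $\|A\|_6\le CK$ makes $|x|^{-1}$ infinitesimally form bounded with respect to $D_A^2$.

The perturbations $W$ and $\{D_A,\sigma\cdot b\}$ map $\cH$ to $\cH^*$ with norm at most $C\sup|O|_*$. We treat $w$ and the products $b\cdot b'$ as further scalar directions. They satisfy $|w|_*\le C$ and $|b\cdot b'|_*\le C|b|_*|b'|_*$.

Let $v=G(\zeta)g$ and $\omega=(C|\operatorname{Im}\zeta|^{-1}+\Lambda_x)^{-2m}$. The imaginary part of $\langle\omega v,g\rangle$ controls $\int\omega w|v|^2$, and the real part of $\langle\omega\Gamma v,g\rangle$ controls $\int\omega\Gamma|D_Av|^2$. The gradient terms are absorbed, since $|\nabla\omega|\le c|\operatorname{Im}\zeta|\Gamma p\,\omega$ and $|\nabla\Gamma|\le C\Gamma p$. Hence
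\begin{equation}\label{CT}
\|\Lambda_x^{-m}G(\zeta)g\|_\cH\le C|\operatorname{Im}\zeta|^{-C}\|\Lambda_x^{-m}g\|_{\cH^*}.
\end{equation}

\step{Step 2: Factorization.}
Write $F=F\tilde F^{2l}$, where $\tilde F=1$ on the support of $F$ and $\tilde F$ has slightly larger support. After $l-1$ differentiations, two adjacent factors $\tilde F(\cK)$ remain undifferentiated. Cut the product between them and expand all other factors by the Helffer-Sj\"ostrand formula \cite{D}. That formula absorbs negative powers of $\operatorname{Im}\zeta$, so we ignore them from now on.

Then $n(x;\cdot)$ is an integral of scalar products of two functionals of $u\in L^2$. Each has the form $u\mapsto v(x)$ or $u\mapsto D_Av(x)$, where
\begin{equation}\label{word}
v=G(\zeta_1)O\,G(\zeta_2)O'\cdots w^{-1/2}\tilde F(\cK)u .
\end{equation}
We may assume that at least three resolvents occur, by extracting $(\cK-i)^{-3}$ from $\tilde F(\cK)$. By \eqref{CT}, $v$ and all intermediate functions in \eqref{word} have weighted $\cH$-norm at most $C\|u\|\prod\|O_i\|_x$. Normalize this quantity to $1$ and rescale so that $p(x)=1$. It remains to show that
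\begin{equation}\label{goal}
|v(x)|^2+|D_Av(x)|^2\le C\Gamma^{-1}(\Gamma+\beta+\beta^{3/2}).
\end{equation}
Only the bounds $\|\cK^i\tilde F(\cK)\|\le C$ are used from here on. So the last claim in (a) follows as well.

\step{Step 3: Local regularity.}
Near $x$ we have $(D_A^2-V')v=g_1+D_Ag_2$, with
\[
|g_1|\le C\Gamma(|v|+|v'|+|D_Av'|),\qquad|g_2|\le C\Gamma|v'|,
\]
where $v'$ is the preceding function in \eqref{word}. The pair $(v,D_Av-g_2)$ solves a first order elliptic system. We apply interior estimates ($L^2\to L^6\to L^\infty$) to the last three functions.

If $\beta\ge1$, we work on a ball of radius $\beta^{-1/2}$ in the transversal gauge. This gives \eqref{goal}, because the local $L^2$ norms are at most $C\Gamma^{-1/2}$. If $\beta\le1$, we work on a unit ball and get
\begin{equation}\label{ell}
|v(x)|+|D_Av(x)|\le C\|v\|_{L^2(B(x,1))}+C\Gamma^{1/2}.
\end{equation}
On a unit ball it is enough to know that $A\in L^6$. This gives the last sentence of the lemma. It also gives the bound for $|x|\le C$, where the Coulomb singularity allows $|v|\le C\Gamma^{-1/2}$ and $|D_Av|\le C\Gamma^{-1/2}|x|^{-1/2}$.

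\step{Step 4: Morawetz estimate.}
Let $\beta\le1$ and $\ell=c/(\Gamma+\beta)$. Put $v^\flat=(D_A^2+1)^{-1}D_A(1_{B(x,2\ell)}g_2)$. Then $\|v^\flat\|+\|D_Av^\flat\|\le C\Gamma^{1/2}$. With $\nabla_A=\nabla+iA$, the function $u=v-v^\flat$ solves $(-\nabla_A^2-V')u=g$ on $B(x,2\ell)$. The source $g$ includes the spin term, and $\|g\|^2\le C(\Gamma+\beta^2/\Gamma)$ on that ball.

For a compactly supported real vector field $X$ and function $\chi$, integration by parts gives
\begin{multline}\label{rellich}
\int2\partial_iX_k\re\overline{\nabla_{A,i}u}\,\nabla_{A,k}u+(2\chi-\nabla\cdot X)(|\nabla_Au|^2-V'|u|^2)+(X\cdot\nabla V'-\Delta\chi)|u|^2\\
=2\re\int\overline{(X\cdot\nabla_Au+\chi u)}\,g+O\Big(\int|X||B||u||\nabla_Au|\Big).
\end{multline}
Take $X=\phi_\ell(y)\,y/|y|$, where $y$ is measured from a point $x'$ near $x$, and take $\chi=\frac12\nabla\cdot X$. Near $x'$ the first term is non-negative and $-\Delta\chi=4\pi\delta_{x'}$. Using Hardy's inequality and $|\nabla V'|+|B|\le C/\ell$, we obtain
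\begin{equation}\label{mor}
|u(x')|^2\le C\ell^{-1}\big(\|u\|^2+\|D_Au\|^2\big)+C\ell\|g\|^2,
\end{equation}
with norms taken on $B(x,2\ell)$. The right side is at most $C\Gamma^{-1}(\Gamma+\beta)$. With \eqref{ell} this proves \eqref{goal}, and hence (a).

\step{Step 5: Proof of (b).}
Where $\tau r\ge C$ we have $-V'\ge w/8$. Let $\Pi$ be the spectral projection of $\cK$ for the support of $\tilde F$, which we take inside $[-\frac1{16},\frac1{16}]$. For a cutoff $\chi$ on scale $r$ supported in this region, the IMS formula gives
\[
\tfrac18\|\chi u\|^2\le\|\chi u\|\,\|\chi\cK u\|+C\Theta^{-2}\|1_{\operatorname{supp}\chi}u\|^2 .
\]
Since the range of $\Pi$ is invariant under $\cK$, it follows that $\|\chi\Pi\|\le C\Theta^{-1}\|1_{\operatorname{supp}\chi}\Pi\|$. Iterating, $\|1_{B(x,r/4)}\Pi\|\le C\Theta^{-m}$. Outside this ball $\Lambda_x\ge c\Theta$. So all weighted norms in Step 2 gain a factor $\Theta^{-m}$.

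\step{Step 6: Proof of (c).}
We return to unscaled units. Let $t$ be the radius at which $\Theta$ equals a small constant, and let $\Gamma_t\asymp t^{-1/2}$ be the value of $\Gamma$ there. We may assume $r(x)\le t/8$. On $B(t)$ we have $\dot V'\ge c/|x|$.

Remove the source $D_Ag_2$ on $B(t)$ as in Step 4, now with $(D_A^2+p^2)^{-1}$. Use \eqref{rellich} with $\omega=r^{-\eta}\phi_t$, $X=\omega x$ and $\chi=\frac12\nabla\cdot X-\omega$. The left side is $\int\omega\dot V'|u|^2$ up to
\[
C\eta\int\omega\big(|\nabla_Au|^2+|u|^2/|x|\big)+Ct^{-\eta}/\Gamma_t,
\]
where the last term comes from the cutoff at $|x|\asymp t$. The magnetic and spin terms are bounded by the same integral with the small constant $c$ in place of $\eta$. The other sources cost a further small multiple of this integral, plus $Ct^{1-\eta}\Gamma_t\le Ct^{-\eta}/\Gamma_t$. The choice $X=0$, $\chi=\omega$ controls $\int\omega|\nabla_Au|^2$. For small $\eta$ and $c$ we conclude that
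\[
\int_{B(t/2)}r^{-\eta}\big(p^2|v|^2+|D_Av|^2\big)\le Ct^{-\eta}/\Gamma_t .
\]
Since $\Gamma(x)\le C\Gamma_t$, the first term in \eqref{mor} gains a factor $(r(x)/t)^\eta\le C\Theta(x)^{2\eta/3}$. The second term is at most $C\Theta$ in the units of Step 4, where $\ell\asymp1/h$, so it has this gain too. With \eqref{ell} this proves (c).

\step{Step 7: Proof of (d).}
Compare the functions \eqref{word} of the two problems, with the same $u$. Inside $B(x_0,r/8)$ they satisfy the same equations. Multiply their difference by a cutoff on scale $r$. The commutator with the cutoff is bounded from $\cH$ to $\cH^*$ and is supported where $\Lambda_x\ge c\Theta$. By \eqref{CT} and induction along \eqref{word}, all differences have weighted norm $O(\Theta^{-m})$ on slightly smaller balls. Steps 3 and 4, applied to the differences, give (d).
\end{proof}

\subsection{Short times}

For $|x|\ge1$ let $A_x(y)=|x|^{1/2}A(x+|x|y/2)$, and put
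\[
L(A)=\|A\|_{W^{2,4}(B(2))}+\sup_{|x|\ge1}\|A_x\|_{W^{2,24}(B(1))}.
\]
We call $A$ \emph{regular} if $L(A)\le C$.

\begin{lemma}\label{flat}
Consider a flat problem at $x_0$ with $\tau r\le C$ and $\Gamma\ge h$, in units where $p=1$. Let $x\in B(x_0,r/16)$.
\begin{itemize}
\item[(i)] Let $\e=0$ and $\varphi=\varphi_\tau$. Suppose that $h\le\beta\le\Gamma$, that $|\nabla A|\le C\beta$, and that the $C^{7/8}$ seminorm of $\nabla A$ is at most $C\beta^{15/8}$. Let $n^0$ correspond to the constant data $(V(x),0)$. Then, with $\varsigma=\beta/\Gamma$,
\[
|n(x)-n^0(x)|\le C\varsigma(\Gamma+\varsigma^{7/8}).
\]
\item[(ii)] If $A$ is regular and $\int\varphi\,dt=0$, then
\[
\|n(\cdot\,;b)\|_{L^2(B(x_0,r/16))}\le C\Gamma^{-2}(\Gamma+\Theta^{-1})\|\nabla b\|.
\]
\item[(iii)] If $A$ is regular, $\e=0$ and $\Gamma\ge c$, then the root mean square of the current $n$ over $B(x_0,r/16)$ is at most $Ch^2$.
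\end{itemize}
\end{lemma}

\begin{proof}
We dilate about $x$, in the gauge $A(x)=0$. Write $\dot V+\dot A=2V(x)+E$. Then $|E|\le C\beta|y|$, with $\beta=h$ in (ii). Suppose that $\varphi$ is a $t$-derivative. As $V(x)\ge c$, we can solve \eqref{ibp} and \eqref{vir} for $n(x;\bO)$. It equals $\tau/V(x)=O(\Gamma)$ times a fixed combination of
\begin{equation}\label{lv}
n(x;\bO),\qquad n(x;\dots,\dot O_i,\dots),\qquad n(x;\bO,E),
\end{equation}
with new bumps and spectators. Note that $\Gamma\|E\|_x\le C\varsigma$.

(i) Write $E=E_1+E_2$, where $E_1$ is the linear part of $E$, cut off at $|y|=1/\beta$. Then $|E_1|+|\dot E_1|\le C\beta|y|$ and $|E_2|\le C(\beta|y|)^{15/8}$. Apply \eqref{lv} once. By Lemma~\ref{apriori}(a), the term containing $E_2$ is $O(\varsigma^{15/8})$. Apply \eqref{lv} again to the other terms. Those that now contain $E_1$ or $E$ are $O(\varsigma\Gamma+\varsigma^2)$.

What remains is $O(\Gamma^2)$ times terms that contain only spectators. The same combination represents $n^0$, for which $E=0$. Interpolate linearly between the two sets of data. The direction of interpolation is $O(\beta|y|)$, so its norm is $O(\varsigma/\Gamma)$. Hence the remaining terms differ by $O(\varsigma\Gamma)$.

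(ii) Divide space into cubes $Q$ of side $1/\Gamma$. For $x\in Q$, replace $b$ by $b-b_Q$, where $b_Q$ is the mean over $Q$, and apply \eqref{lv}. Each direction that appears is a finite sum of directions independent of $x$, with coefficients bounded on $Q$. To see this, expand $y$, $V(x)$ and $A(x)$ around the center of $Q$.

The form $N$ is symmetric, so Lemma~\ref{apriori}(a) bounds it on $L^1\times L^\infty$ and on $L^\infty\times L^1$. By interpolation, for $b'$ supported in a cube $Q'$,
\[
\|n(\cdot\,;b',\bO)\|_{L^2(Q)}\le C\Gamma^{-1}\big(1+\Gamma\operatorname{dist}(Q,Q')\big)^{-m}\|b'\|\prod\|O_i\|_x .
\]
Therefore
\[
\|n(\cdot\,;b)\|_{L^2(Q)}\le C(\Gamma+\Theta^{-1})\Gamma^{-1}\big\|\Lambda_Q^{-m}\big(|b-b_Q|+\Gamma^{-1}|\nabla b|\big)\big\|,
\]
where $\Lambda_Q$ is the weight of the center of $Q$. Apply Poincar\'e's inequality, square, and sum over $Q$.

(iii) Reflect through $x$, again with $A(x)=0$. The current at $x$ vanishes if $V$ and the spectators are even and $A$ is odd. By Morrey's inequality the even part of $A$ is at most $C|y|^2(h^2+\mathcal M(x))$, where $\mathcal M^4$ is the maximal function of $|\nabla^2A|^4$. By regularity, $\mathcal M$ has root mean square $O(h^2)$. So we may drop the even part of $A$.

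The odd part of $A$ and the odd parts of the scalar data are $O(h|y|)$. The current vanishes if either of these is switched off, by time reversal in the first case and by reflection in the second. It is therefore a mixed second difference, of size $O(h^2)$.
\end{proof}

\subsection{Regularity of critical points}

Let $J$ be the current, defined by $\Psi'(A)a=\int J\cdot a$. For fixed $R$, Lemma~\ref{apriori} shows that $|x|^{1/2}J$ is bounded and rapidly decaying, uniformly for $\|\nabla A\|\le K$. So $\Psi$ is weakly continuous on this ball. Hence $\pm\Psi+\kappa^{-1}\|\nabla A\|^2$ attains its minimum there. A minimizer satisfies $L(A)<\infty$ and
\begin{equation}\label{EL}
2\Delta A=\kappa'J,\qquad|\kappa'|\le\kappa .
\end{equation}

\begin{proposition}\label{regular}
For bounded $\kappa$, a solution of \eqref{EL} with $\|\nabla A\|\le K$ satisfies $L(A)\le C(\|\nabla A\|+\kappa)$. Moreover, if $A$ is any regular field, the densities of $f'(D_A^2-V)$ and $f'(-\Delta-V(x))$ differ at $x$ by at most $C|x|^{-2}$.
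\end{proposition}

\begin{proof}
Let $L=L(A)$ and $L_1=C(2+L)^{12/19}$. The Gagliardo-Nirenberg inequality gives $|\nabla A|\le L_1r^{-3/2}$ for $|x|\ge1$. Also $L\le L_1^{15/8}$. Fix $|x|\ge C$ and put $\beta=L_1r^{-1/2}$. We split the sum \eqref{dec1} for $J(x)$ into three parts.

The terms with $\tau r\ge C$ contribute $O(r^{-3}L_1^{3/2})$, by Lemma~\ref{apriori}(b).

For $\tau r\le C$ and $\Gamma\ge\beta$, use Lemma~\ref{apriori}(d) and Lemma~\ref{flat}(i). Here $n^0=0$ by time reversal. These terms contribute at most $Cr^{-2}\sum\Gamma\varsigma(\Gamma+\varsigma^{7/8})\le Cr^{-2}\beta$.

Each remaining term is at most $Cr^{-2}(\beta+\beta^{3/2})$. If $|x|\ge cR$, there are at most $C\log L_1$ of them. If $|x|\le cR$, write $\psi=\psi(0)+(\psi-\psi(0))$. For the constant part, the terms with $\tau<\tau_1$ add up to the current of $(f-f_{\tau_1})'(D_A^2-V)$. This is covered by Lemma~\ref{apriori}(a). The second part is supported far from $x$, so $\|\tau(\psi-\psi(0))\|_x\le C\tau_0/\tau$, which is summable.

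Altogether
\[
|J(x)|\le Cr^{-5/2}L_1^{3/2}\log L_1\le Cr^{-5/2}(1+L)^{19/20}.
\]
For $|x|\le C$, the argument used for the third part gives $|J|\le C|x|^{-1/2}$. Elliptic estimates for \eqref{EL} now give $L\le C\|\nabla A\|+C\kappa(1+L)^{19/20}$. Since $L<\infty$, the first claim follows.

The same three estimates, with $\iota=1$, $\psi=1$ and $L\le C$, prove the second claim.
\end{proof}

\subsection{Proof of Theorem~\ref{weak}}

Let $r_j=2^j$ for $j\ge0$. Let $\chi_j$ be a dyadic partition of unity supported in shells $S_j$, with $S_0$ a ball. Put $h_j=r_j^{-1/2}$, $\Gamma_j=\e+\tau r_j$ and $\Theta_j=\Gamma_j/h_j$. We use the scale invariant norms
\[
[b]_{q,j}^q=r_j^{-3}\int_{S_j}|r_j^{1/2}b|^q\Big(\frac r{|x|}\Big)^{1/2},\qquad
\delta_j(b)^2=\int_{|i-j|\le1}\big(|\nabla b|^2+r^{-2}|b|^2\big),
\]
where the last integral is over the union of the shells $S_i$ with $|i-j|\le1$. By Hardy's inequality, $[b]_{2,j}+[\dot b]_{2,j}\le C\delta_j(b)$ and $\sum_j\delta_j(b)^2\le C\|\nabla b\|^2$. We abbreviate $\delta_j=\delta_j(A)$.

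Let $A$ be regular. Let $b$ be supported in $S_j$ and $b'$ in $S_i$, with $i\le j$. Lemma~\ref{apriori} and interpolation give, for $1/q+1/q'=1$,
\begin{align}
|N(b)|&\le C\frac{r_j}{\Gamma_j}(1+\Theta_j)\,[b]_{1,j},\label{N1}\\
|N(b,b')|&\le C\frac{r_j}{\Gamma_i\Gamma_j}\Big(\frac{r_i}{r_j}\Big)^{1/q'}\omega\,[b]_{q,j}[b']_{q',i}.\label{N2}
\end{align}
Here $\omega=1+\Theta_j$ in general, and $\omega=(1+\Theta_j)^{-m}$ if $j-i\ge5$. Both bounds gain a factor $\Theta_j^{-m}$ if $\tau r_j\ge C$. An additional direction $O$ contributes a factor $\sup\|O\|_x$, taken over the shells involved. If $L(A)$ is small and $\Theta_j\le1$, we may take $\omega=\Theta_j^\eta$.

Now let $\Theta_j\ge1$, $|i-j|\le4$ and $\int\varphi\,dt=0$. Then
\begin{align}
|N(b,b')|&\le C\frac{r_j}{\Gamma_j^2}\big(\Theta_j^{-1}+\Gamma_j\big)[b]_{2,j}\,\delta_i(b'),\label{N3}\\
|N(b)|&\le C\frac{r_j}{\Gamma_j^2}\Big(\big(\Theta_j^{-1}+\Gamma_j\big)\delta_j+h_j\Theta_j^{-m}\Big)[b]_{2,j}.\label{N4}
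\end{align}
To prove these, split $b$ into finitely many pieces supported in small balls. The part of $b'$ away from such a ball gains $\Theta_j^{-m}$. For the rest, pass to the flat problem by Lemma~\ref{apriori}(d) and apply Lemma~\ref{flat}(ii). For \eqref{N4}, first use time reversal in the flat problem to write $N(b)=\int_0^1N(b,A)|_{tA}\,dt$. If $r_j\le C$ or $\tau r_j\ge C$, both bounds already follow from \eqref{N1} and \eqref{N2}.

Finally, for $i\le j$ and fixed $\Theta$, the sum over dyadic $\e$ and $\tau$ satisfies
\begin{equation}\label{sum}
\sum_{\Theta_j\asymp\Theta}\frac{\e\tau r_j}{\Gamma_i\Gamma_j}
=\sum\frac{\e}{\e+\tau r_i}\cdot\frac{\tau r_j}{\e+\tau r_j}\le C(1+j-i).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{weak}]
Let $c$ and $\kappa$ be small. Let $A$ minimize $\pm\Psi+\kappa^{-1}\|\nabla A\|^2$ on the ball $\|\nabla A\|\le c$. By Proposition~\ref{regular}, $L(A)$ is small.

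Let $a$ be supported in $S_j$. Insert \eqref{dec2} and \eqref{gv} into \eqref{dec1}. This writes $\int J\cdot a$ as a sum over $(\e,\tau)$ of terms
\[
\e\tau N(a),\qquad\e\tau N(\dot a),\qquad\e\tau N(a,\dot A).
\]
The first term of \eqref{dec2} is of the first kind, because $\e_0$ is fixed. By time reversal, $N(b)=\int_0^1N(b,A)|_{tA}\,dt$ for $b=a$ and $b=\dot a$.

Decompose $A$ and $\dot A$ by means of $\chi_i$. Every term is now bilinear, and one of its two arguments, $a$ or $\chi_iA$, is controlled in $H^1$. If $|i-j|\le4$, $\Theta_j\ge1$ and $\tau r_j\le C$, use \eqref{N3}. Otherwise use \eqref{N2} with $q=2$. In all cases the dependence on the dyadic parameter $\Theta$ is summable. By \eqref{sum},
\[
\Big|\int J\cdot a\Big|\le C\delta_j(a)\sum_i2^{-|i-j|/3}\delta_i .
\]
Take $a=\chi_jA$ and sum over $j$. With \eqref{EL} we get $\|\nabla A\|^2\le C\kappa\|\nabla A\|^2$. So $A=0$ if $\kappa$ is small. This holds for both signs, which is the theorem.
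\end{proof}

\subsection{Proof of Theorem~\ref{local}}

We first compare $E_\psi$ with the smoothed trace. Let $f(t)$ be the average of $\min(t+\mu\tau_0,0)$ with respect to a smooth probability density in $\mu\in(1,2)$ with mean $3/2$. Suppose that $\tilde V\in\cV$ equals $V+\frac32\tau_0$ on the support of $\psi$. Put $H=D_A^2-\tilde V$ and $\gamma=f'(H)$. Jensen's inequality and the IMS formula give
\begin{equation}\label{sand}
\Tr\psi^2f(H)\le E_\psi(V,A)\le\Tr(D_A^2-V)\psi\gamma\psi=\Tr\psi^2f(H)+\mathcal G(A).
\end{equation}
Here
\[
\mathcal G(A)=\Tr\psi^2g(H)+\Tr|\nabla\psi|^2f'(H),\qquad g(t)=(t+\tfrac32\tau_0)f'(t)-f(t).
\]
The function $g$ is $O(\tau_0)$ and is supported in $[-2\tau_0,-\tau_0]$. So Lemma~\ref{apriori}(a) and Proposition~\ref{regular} imply
\begin{equation}\label{gap}
|\mathcal G(A)|\le CR^{-1/2}\quad\text{for regular }A.
\end{equation}
Both $g$ and $\tau_0f'$ are of the form allowed in \eqref{Psi}. Hence Theorem~\ref{weak} applies to all three traces in \eqref{sand}, and
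\begin{equation}\label{small}
|\Delta_\psi(V,A)|\le CR^{-1/2}+C\|\nabla A\|^2\quad\text{if }\|\nabla A\|\le c.
\end{equation}

To prove Theorem~\ref{local}, rescale so that $\ell=R$ and $p^2=1/R$. For bounded $R$ the claim follows from \eqref{LT}. Otherwise, move the center of the ball to distance $4R$ from the origin. Choose a radial potential $R^{-1}v_0(|x|/R)\in\cV$ with $v_0=1$ on $[2,6]$. This only requires that $v_0\asymp1/r$ and $(r^2v_0)'\ge c$. Add to it a cutoff of $V-R^{-1}+\frac32\tau_0$. The sum $\tilde V$ lies in $\cV$ because $c_*$ is small.

Let $X=\int_{B(2\ell)}|\nabla A|^2$. If $X$ is small, subtract the mean of $A$, cut it off, and use \eqref{small}. If $X\ge c$, we use \cite[Theorems 3.1 and 3.2]{EFS2}. In the present units they imply that $E_\psi(V,A)$ minus the Weyl term is at least $-C-X$ for all $A$, and at most $C+CX^{1/2}$ if $X\le R$. If $X\ge R$, we have $\Delta_\psi\le-E_\psi(V,0)\le CR^{1/2}$. In all these cases $|\Delta_\psi|\le CX$. \qed

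\section{The Scott term}\label{sec:scott}

\subsection{Stability}

\begin{lemma}\label{stab}
We have $0<\kc<\infty$, and the infimum in \eqref{kcr} is attained. For $\kappa<\kc$ and fixed $t$ and $C_0$, the quantity $E_{\phi_t}(|x|^{-1}+C_0,A)+\kappa^{-1}\|\nabla A\|^2$ is bounded below.
\end{lemma}

\begin{proof}
Suppose that the last claim fails along a sequence $A_n$. Then $\lambda_n=\|\nabla A_n\|^2\to\infty$. After a dilation we have $\|\nabla A_n\|=1$, and there are density matrices $\gamma_n$ supported in $B(\lambda_nt)$ with
\[
K_n+\kappa^{-1}\le\Tr(|x|^{-1}+C_0/\lambda_n)\gamma_n,\qquad K_n=\lambda_n\Tr D_{A_n}^2\gamma_n .
\]
For $\theta>0$ and $r_0\ge1$, inequality \eqref{LT} gives
\[
\Tr1_{|x|>r_0}|x|^{-1}\gamma_n\le\theta K_n+C_\theta\lambda_n^{-1}+Cr_0^{-1/4},\qquad
\Tr1_{|x|\le r_0}\gamma_n\le\theta K_n+C_{\theta,r_0}.
\]
On the support of $\gamma_n$ we have $C_0/\lambda_n\le C/|x|$. Near the origin, $|x|^{-1}$ is form bounded with respect to $D_{A_n}^2$, uniformly in $n$. Hence $K_n$ is bounded, and the contribution of $|x|>r_0$ is $O(r_0^{-1/4})$ as $n\to\infty$.

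Moreover, $\Tr(1-\Delta)\phi_{r_0}\gamma_n\phi_{r_0}$ is bounded. Pass to weak limits $A$ and $\gamma$. Then $D_A\gamma=0$, so $\gamma\le P_A$. Local compactness gives $\Tr|x|^{-1}\gamma\ge\kappa^{-1}$. Since $\|\nabla A\|\le1$, this contradicts $\kappa<\kc$.

Now take $\gamma_n=P_{A_n}$ for a minimizing sequence in \eqref{kcr}, dilated so that $\|\nabla A_n\|=1$. The same bounds hold with $K_n=0$ and $\lambda_n=\infty$. They show that $\kc>0$ and that a minimizer exists. The zero mode of \cite{LY} shows that $\kc<\infty$.
\end{proof}

\subsection{Decoupling}

We treat two configurations at once. The \emph{molecule} has a potential of Thomas-Fermi type, $\psi=1$ and $R=c_0Z^{2/3}$. An \emph{atom of radius $R$} has $\psi=\phi_R$ and a potential on $B(4R)$ with
\[
|x|V\ge c,\qquad|\partial^\beta V|\le C_\beta|x|^{-1-|\beta|},\qquad\big|V-z/|x|\big|\le C/R .
\]
Put
\[
\cE(A)=\Delta_\psi(V,A)+\kappa^{-1}\|\nabla A\|^2,\qquad\cT_A(t)=\int_{d(x)>t}|\nabla A|^2 .
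\]
For an atom we write $s_R(V)=\inf\cE$. Near the $k$-th nucleus, either configuration defines an atom $V_k$ of any radius $t\le R$. We call $A$ a \emph{near-minimizer} if $\cE(A)\le\inf\cE+CR^{-1/2}$.

\begin{lemma}\label{decouple}
Let $z_k\kappa\le\bar\kappa<\kc$ for all $k$.
\begin{itemize}
\item[(a)] $\cE(A)\ge-C+c\kappa^{-1}\|\nabla A\|^2$.
\item[(b)] Near-minimizers satisfy $\cT_A(t)\le C\kappa t^{-1/2}$ for $1\le t\le R$.
\item[(c)] $|\inf\cE-\sum_ks_t(V_k)|\le Ct^{-1/2}$ for $C\le t\le R/2$.
\end{itemize}
\end{lemma}

\begin{proof}
\step{Step 1: Localization.}
Complete the cutoffs $\phi_t$ at the nuclei to a quadratic partition of unity. Use cells of radius $\ell=\lambda d(x)$, with $\lambda$ small. The IMS error $I$ is at most $C\ell^{-2}$. In each cell put $p^2=V+\ell^{-2}$, evaluated at the center. Then $p^2\ell\le C\lambda$ for large $t$, and $\sum p^3\ell\le C_\lambda t^{-1/2}$.

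In cells where $p\ell$ is large, Theorem~\ref{local} applies to $V$ and to $V+I$. In the other cells we use \eqref{LT}. Given $\eta>0$ and $\lambda$ small, the field changes the sum of the energies of all cells by at most $C_\eta t^{-1/2}+\eta\cT_A(t/4)$.

To remove $I$, we use concavity in the form
\begin{equation}\label{conc}
E(V+I,A)\ge E(V,A)+\theta E(V+I/\theta,A).
\end{equation}
At $A=0$ take $\theta=(p\ell)^{-2}$ in a cell and $\theta=1/t$ near a nucleus. By \eqref{LT}, the total cost is $C_\eta t^{-1/2}$. The IMS formula and the variational principle now give, for all $A$,
\begin{align}
\Delta_\psi(V,A)&\le\sum_k\Delta_{\phi_t}(V_k,A)+C_\eta t^{-1/2}+\eta\cT_A(t/4),\label{up}\\
\Delta_\psi(V,A)&\ge\sum_k\big(E_{\phi_t}(V_k+I,A)-E_{\phi_t}(V_k,0)\big)-C_\eta t^{-1/2}-\eta\cT_A(t/4).\label{down}
\end{align}

\step{Step 2: Truncating the field.}
Let $\nu\ge2$, with $\nu t\le R$ in the molecular case. On $B(R_k,t)$ let $A^k$ be $A$ minus its mean over the boundary sphere. Extend $A^k$ harmonically to the annulus $t<|x-R_k|<\nu t$, with value zero on and beyond the outer sphere. Expand in spherical harmonics of degree at least $1$. The energy of this extension exceeds that of the best extension with a free outer boundary by a factor of at most $1+C\nu^{-3}$. Hence
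\begin{equation}\label{trunc}
\sum_k\|\nabla A^k\|^2\le\|\nabla A\|^2-\cT_A(\nu t)+C\nu^{-3}\cT_A(t).
\end{equation}

\step{Step 3: Coercivity.}
Combine \eqref{down}, \eqref{trunc} and Lemma~\ref{stab}, with $\nu$ large, $\eta$ small and $t$ fixed. This shows that $\inf\cE\ge-C$ at a fixed coupling slightly above the allowed range. Part (a) follows.

Apply (a) to the atom $V_k+C_\eta/t$. For bounded $\|\nabla A\|$ it gives $E_{\phi_t}(V_k+tI,A)\ge-C_\eta t^{1/2}$. By \eqref{conc}, we may then drop $I$ in \eqref{down}. With \eqref{trunc} we obtain
\begin{equation}\label{down2}
\cE(A)\ge\sum_ks_t(V_k)+\kappa^{-1}\Big(\cT_A(\nu t)-C(\nu^{-3}+\eta)\cT_A(t/4)\Big)-C_\eta t^{-1/2}.
\end{equation}

\step{Step 4: Decay.}
Consider an atom first. Let $X$ be the supremum of $\kappa^{-1}u^{1/2}\cT_A(u)$ over $1\le u\le R'\le R$ and over near-minimizers $A$ of radius $R'$. By (a), $X$ is finite, and bounded values of $u$ contribute $O(1)$.

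Insert a near-minimizer of radius $t$ into \eqref{up}. This gives $s_{R'}\le s_t+C(\eta X+C_\eta)t^{-1/2}$. Comparing with \eqref{down2} at $t=u/\nu$, we find
\[
X\le C_{\nu,\eta}+C\nu^{1/2}(\nu^{-3}+\eta)X .
\]
Choose $\nu$ large and then $\eta$ small. This proves (b), and the same two inequalities prove (c).

For the molecule, insert into \eqref{up} the sum of the atomic near-minimizers, each multiplied by $\phi_{2t}$. By (b) for atoms and Hardy's inequality outside a ball, the cutoff costs $Ct^{-1/2}$. So $\inf\cE\le\sum_ks_t(V_k)+Ct^{-1/2}$. Now \eqref{down2} gives (b) and (c) as before for $t\le R/\nu$. The remaining values of $t$ follow from the atomic case.
\end{proof}

\subsection{Proof of Theorem~\ref{scott}}

By Lemma~\ref{decouple}(c) the limit $s(\kappa)$ exists. By scaling,
\begin{equation}\label{rate}
s_R(z/|x|)=z^2s(z\kappa)+O(R^{-1/2}).
\end{equation}
As a limit of infima of affine functions, $s$ is concave and non-decreasing in $1/\kappa$. Also $s\le0$. By Lemma~\ref{decouple}(a), near-minimizers satisfy $\|\nabla A\|^2\le C\kappa$. So \eqref{small} gives $s(\kappa)=0$ for small $\kappa$.

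Let $\kappa_1$ be the supremum of the zeros of $s$. By concavity, $s$ is strictly decreasing beyond $\kappa_1$. It remains to prove that $\kappa_1<\kc$. Assume instead that $s=0$ on $(0,\kc)$.

\step{Step 1: A test inequality.}
Let $\tilde A$ and a density matrix $\gamma$ be supported in $B(r_0)$, with $r_0\le1$. We claim that
\begin{equation}\label{test}
\Tr(D_{\tilde A}^2-|x|^{-1})\gamma+\kc^{-1}\|\nabla\tilde A\|^2\ge-\omega(r_0),
\end{equation}
where $\omega$ is finite and $\omega(r_0)\to0$ as $r_0\to0$. Indeed, \eqref{up} and our assumption give $\Delta_{\phi_R}(|x|^{-1},\tilde A)+\kc^{-1}\|\nabla\tilde A\|^2\ge-CR^{-1/2}$. As a trial state, add to $\gamma$ the non-magnetic minimizer for $E_{\phi_R}$, cut off smoothly to $|x|>r_0$. For fixed $R$ the cost of this cutoff vanishes as $r_0\to0$.

\step{Step 2: A trial state.}
Let $A$ attain \eqref{kcr}. Put $P=P_A$, $\cT=\cT_A$ and $\cN(t)=\Tr1_{|x|>t}|x|^{-1}P$. For $\theta\ge0$ and $T\ge2$ define
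\[
g=\theta(T-|x|)_+,\qquad Y=P+\lambda^{-1}(1-P)gP,\qquad\lambda=\nu t/r_0 ,
\]
with $t>2T$. Then $\|Y\|_{\rm op}^2\le1+O(\lambda^{-2})$ and $D_AY=-i\lambda^{-1}(\sigma\cdot\nabla g)P$. For $|x|>T$ we have $Y=P(1-\lambda^{-1}gP)$.

Take the density matrix $\phi_tYY^*\phi_t/\|Y\|_{\rm op}^2$ and the truncation of $A$ from \eqref{trunc}, in the matching gauge. Shrink both by the factor $\lambda$ and insert them into \eqref{test}. The terms of order $\lambda$ cancel, because $A$ attains \eqref{kcr}. As $t\to\infty$ we are left with
\begin{equation}\label{test2}
\Tr|\nabla g|^2P-2\mathcal Q+C_{\nu,r_0}\,t\cN(t/2)+\frac\lambda\kc\big(C\nu^{-3}\cT(t)-\cT(\nu t)\big)\ge-\omega(r_0)-o(1),
\end{equation}
where
\[
\mathcal Q=\re\Tr|x|^{-1}(1-P)gP=\frac12\iint|P(x,y)|^2\big(g(x)-g(y)\big)\big(|x|^{-1}-|y|^{-1}\big).
\]
The integrand is non-negative, since $g$ and $|x|^{-1}$ both decrease with $|x|$.

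\step{Step 3: Tails.}
Apply \eqref{LT} to $\chi_jP\chi_j$, whose kinetic energy is $\Tr|\nabla\chi_j|^2P$. Use Young's inequality and sum over the shells beyond radius $t$. For every $\eta>0$ this gives
\[
\cN(t)\le\eta(\cN+\cT)(t/8)+C_\eta/t .
\]
Combine this with \eqref{test2} for $g=0$ and $r_0=1$. For $y(t)=t(\cN+\cT)(t)$ we find
\[
y(\nu t)\le(C\nu^{-2}+C_\nu\eta)\sup_{u\le\nu t}y(u)+C_{\nu,\eta}.
\]
Choosing $\nu$ large and then $\eta$ small, we see that $y$ is bounded.

\step{Step 4: Contradiction.}
Suppose first that $P$ has finite rank. Then $t\cN(t/2)\to0$. Choose $t\to\infty$ so that $\nu t\,\cT(\nu t)$ approaches its upper limit. Along this sequence the last term on the left of \eqref{test2} is at most $o(1)$. Letting $r_0\to0$ gives $\Tr|\nabla g|^2P\ge2\mathcal Q$. For large $T$, however, $\mathcal Q$ is a positive multiple of $\theta$, while the left side is $O(\theta^2)$. This is impossible for small $\theta$.

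Suppose now that $P$ has infinite rank. By Step 3, $\|A\|_{L^6(|x|>t)}^2\le C/t$. So every zero mode $u$ satisfies $\|u\|_{L^6(t/2<|x|<2t)}\le Ct^{-1}\|u\|$ for $t\ge1$. By H\"older's inequality, at most half of its mass lies in the layer $||x|-t|\le ct$. Applied to the columns of $P$, this gives
\[
\mathcal Q\ge c\theta\Tr1_{1\le|x|\le T/2}P .
\]
Step 3 also shows that $\Tr1_{T/2\le|x|\le T}P\le C$. Hence, for small fixed $\theta$, the quantity $\Tr|\nabla g|^2P-2\mathcal Q$ tends to $-\infty$ as $T\to\infty$. With $r_0=1$, all other terms in \eqref{test2} are bounded independently of $T$. This is again a contradiction. \qed

\section{Semiclassics with Scott term}\label{sec:sc}

By Lemma~\ref{decouple}(c) and \eqref{rate}, the asymptotics \eqref{sc1} follows once we show that
\begin{equation}\label{screen}
|s_R(V_k)-s_R(z_k/|x|)|\le CR^{-1/2}.
\end{equation}
Write $V_k=z/|x|+W$ and multiply $W$ by $\phi_{4R}$. Then $|\partial^\beta W|\le Cc_0R^{-1}|x|^{-|\beta|}$. For small $c_0$ the potentials
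\[
\tilde V_\zeta=z/|x|+\zeta W+\tfrac32\tau_0\phi_{4R},\qquad0\le\zeta\le1,
\]
belong to $\cV$. Let $\Psi_\zeta$ be the corresponding functional \eqref{Psi}, with $\psi=\phi_R^2$ and with $f$ as in \eqref{sand}. Put
\[
\cF_\zeta(A)=\Psi_\zeta(A)-\Psi_\zeta(0)+\kappa^{-1}\|\nabla A\|^2 .
\]
Let $A_\zeta$ minimize $\cF_\zeta$ on a fixed ball $\|\nabla A\|\le K$ that contains all near-minimizers of $\cE$. By Proposition~\ref{regular}, $A_\zeta$ is regular. By \eqref{sand} and \eqref{gap}, it is a near-minimizer of $\cE$, and
\begin{equation}\label{FE}
\min\cF_\zeta=s_R(z/|x|+\zeta W)+O(R^{-1/2}).
\end{equation}
Lemma~\ref{decouple}(b) gives $\delta_j\le C\min(r_j,R)^{-1/4}$ for $A=A_\zeta$. Interpolating with the regularity bound, we get
\begin{equation}\label{supsmall}
r^{1/2}|\dot A|\le C\min(r,R)^{-c}.
\end{equation}

\subsection{Decay of the field}

\begin{proposition}\label{decay}
For large $R$, the field $A=A_\zeta$ satisfies $\delta_j\le C\omega_j$, where
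\[
\omega_j=r_j^{-1/2}+(\log R)^Cr_j^{-2/3}.
\]
\end{proposition}

\begin{proof}
Put $c_{ij}=(r_i/r_j)^{3/4}$ for $i\le j$ and $c_{ij}=(r_j/r_i)^{1/3}$ for $i\ge j$. Let $T$ be large. We show that if $a$ is supported in $S_j$ and $\delta_j(a)\le1$, then
\begin{equation}\label{contr}
\Big|\int J\cdot a\Big|\le C_T\omega_j+\frac CT\sum_ic_{ij}\delta_i .
\end{equation}
For $r_j\le C_T$ this follows from the pointwise bound on $J$ in the proof of Proposition~\ref{regular}. So let $r_j$ be large.

\step{Step 1: Coarse energy scales.}
The terms of \eqref{dec1} with $\tau r_j\ge T^{-3}$ contribute at most $C_Th_j$. This follows from Lemma~\ref{flat}(iii) and Lemma~\ref{apriori}(b),(d).

For the other terms use \eqref{dec2} with $\e_0=1/T$. By \eqref{N4}, the first term of \eqref{dec2} contributes at most
\[
C\sum_{\tau r_j\le T^{-3}}\tau r_jT^2(\delta_j+h_j)\le\frac CT(\delta_j+h_j).
\]
By \eqref{gv}, the rest is a sum of terms $\e\tau N(a)$, $\e\tau N(\dot a)$ and $\e\tau N(a,\dot A)$. In all of them $\Gamma_j\le2/T$.

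\step{Step 2: The terms with $\Theta_j\ge T$.}
By \eqref{N4} and \eqref{sum}, the first two kinds contribute $C\delta_j/T+Ch_j$. In the third kind, split $\dot A=\sum_i\chi_i\dot A$. Use \eqref{N3} if $|i-j|\le4$. Use \eqref{N2} with $a\in L^6$ if $i<j-4$, and with $q=2$ if $i>j+4$. The total is at most $CT^{-1}\sum_ic_{ij}\delta_i$.

\step{Step 3: The terms with $\Theta_j\le T$.}
By \eqref{N1}, the first two kinds contribute $C_Th_j$. To the third kind we apply \eqref{gv} a second time. This produces $\e^2\tau$ times
\[
N(a,\dot A),\qquad N(\dot a,\dot A),\qquad N(a,\ddot A),\qquad N(a,\dot A,\dot A).
\]
By regularity, $[\dot A]_{2,i}+[\ddot A]_{2,i}\le C$. Also $\e\le Th_j$. So \eqref{N2} with $q=2$ bounds the sum of the first three by $C_Th_j$.

For the last one, write
\[
N(a,\dot A,\dot A)=\sum_iN(a,\chi_i\dot A,b_i),\qquad b_i=\Big(\chi_i+2\sum_{i'>i}\chi_{i'}\Big)\dot A .
\]
By \eqref{supsmall}, $\e|b_i|_*\le C\min(r_i,R)^{-c}$. Apply \eqref{N2} with the exponents of Step 2, taking $q=2$ also for $|i-j|\le4$. Since $\tau$ takes at most $C\log R$ values, we get the bound
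\[
C_T\log R\sum_ic_{ij}\min(r_i,R)^{-c}\delta_i .
\]
The coefficient of $c_{ij}\delta_i$ is at most $1/T$ unless $r_i\le C_T(\log R)^{1/c}$. Those shells contribute at most $C_T(\log R)^Cr_j^{-2/3}$. This proves \eqref{contr}.

\step{Step 4: Maxwell's equation.}
By \eqref{EL} and duality, $\delta_j\le C\sup|\int J\cdot a|$. The supremum is over $a=\Delta^{-1}\nabla\cdot b$ and $a=r_j^{-1}\Delta^{-1}b$, with $b$ supported near $S_j$ and $\|b\|\le1$. Such an $a$ is harmonic away from $S_j$. For $j\ge5$, gauge invariance lets us subtract $\nabla\big(\phi_{r_j}(x)\,a(0)\cdot x\big)$ from it. Then
\[
\delta_l(a)\le C\min\big((r_l/r_j)^{3/2},(r_j/r_l)^{1/2}\big).
\]
Apply \eqref{contr} to each $\chi_la$. The last kernel and $c_{ij}$ are both bounded on $\ell^\infty$, and both map $\omega$ to at most $C\omega$. So for large $T$ we can iterate the resulting inequality for the bounded sequence $\delta_j$. This gives $\delta_j\le C\omega_j$.
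\end{proof}

\subsection{Independence of the screening}

We claim that at $A=A_\zeta$
\begin{equation}\label{deriv}
|\partial_\zeta\cF_\zeta(A)|\le CR^{-1/2}.
\end{equation}
The derivative is $\sum_\tau\tau N(W)$ at $A$, minus the same sum at $0$. Apply \eqref{dec2} and \eqref{gv}. Write each difference between $A$ and $0$ as an integral along the path $tA$. The derivative becomes a sum of terms
\[
\e\tau N(\chi_jb,W'),\qquad b\in\{A,\dot A\},\quad W'\in\{W,\dot W\},
\]
evaluated at the regular fields $tA$. Here $[\chi_jb]_{2,j}\le C\delta_j$. We distinguish three cases.

If $r_j\le CR$ and $\Theta_j\le1$, use \eqref{N1} and $|W'|_*\le C/(R\tau)$. Since $\tau\ge R^{-3/2}$, these terms add up to at most
\[
CR^{-1}r_j\delta_j\sum\frac\e{\Gamma_j}\le CR^{-1}r_j\delta_j\log^2(2+R/r_j).
\]

If $r_j\le CR$ and $\Theta_j\ge1$, then $(R\Gamma_j/r_j)W'$ obeys the bounds of a spectator near $S_j$. It also has bounded norm $\|\cdot\|_x$ for $x\in S_j$. So \eqref{N4} applies. With \eqref{sum} it gives
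\[
CR^{-1}r_j^{3/2}\delta_j(\delta_j+h_j).
\]

If $r_j\ge CR$, then $\Theta_j\ge(r_j/R)^{3/2}$ and $S_j$ is far from the support of $W$. So $\|W'\|_x\le CR^{1/2}\Theta_j^{-m}$, and \eqref{N1} gives
\[
CR^{1/2}h_j\delta_j\,R/r_j .
\]

By Proposition~\ref{decay}, the sum over $j$ of these three bounds is at most $CR^{-1/2}+C(\log R)^CR^{-2/3}$. This proves \eqref{deriv}.

For fixed $R$, $\partial_\zeta^2\cF_\zeta$ is bounded on the ball $\|\nabla A\|\le K$. Using $A_\zeta$ as a trial field for nearby values of $\zeta$, we see that $\min\cF_\zeta$ is Lipschitz in $\zeta$ with constant $CR^{-1/2}$. With \eqref{FE} this proves \eqref{screen}, and hence \eqref{sc1}.

\subsection{The trial state}

At each nucleus take the minimizer $A_1$ for radius $R/8$ and multiply it by $\phi_{R/4}$. Let $A$ be the sum of these fields. Each summand is regular. By Lemma~\ref{decouple}(b), \eqref{up}, \eqref{rate} and \eqref{screen},
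\begin{equation}\label{trialA}
\sum_k\Delta_{\phi_k}(V,A)+\kappa^{-1}\|\nabla A\|^2\le\Sigma+CR^{-1/2}.
\end{equation}
Let $\gamma_k$ be the density matrix in \eqref{sand} for the potential $V_k-T\tau_0$ and the $k$-th summand of $A$. Let $\gamma_k^0$ be the one for $T=0$. For large $R$ the constants of the class $\cV$ do not depend on $T$. So Proposition~\ref{regular} gives \eqref{sc3}, and also $\Tr\phi_k^2(\gamma_k^0-\gamma_k)\le C_TR$.

Now use \eqref{sand} and \eqref{gap} for both potentials, with $\gamma_k^0$ as a trial state for $E_{\phi_k}(V-T\tau_0,A)$. We obtain
\[
\Tr(D_A^2-V)\phi_k\gamma_k\phi_k\le E_{\phi_k}(V,A)+T\tau_0\Tr\phi_k^2(\gamma_k^0-\gamma_k)+CR^{-1/2}.
\]
The middle term is at most $C_TR^{-1/2}$. Together with \eqref{trialA} this gives \eqref{sc2} and completes the proof of Theorem~\ref{sc}. \qed

\end{document}
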